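\documentclass[12pt,leqno]{article}
\usepackage{times}
\usepackage{amssymb,amsmath}
\def\pf{{\bf Proof. }}
\def\O{{\cal O}}
\def\L{{\cal L}}
\def\P{{\cal P}}
\def\B{{\cal B}}
\def\g{{\mathfrak g}}
\def\n{{\mathfrak n}}
\def\lv{{\mathfrak l}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\title{On Bruhat cells and character values of finite reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We show that the Bruhat cell which is dense in a conjugacy class controls the values on that class of all irreducible characters of a finite reductive group. This gives a bound $|\chi(g)|\leq C\chi(1)^e$, with $e$ explicit and $C$ depending only on the rank, for every element, in every characteristic and for every isogeny type. One can take $e=1/2$ if and only if the class meets the open cell. For all other classes we determine the best exponent for unipotent characters and, in types $A$ and $E$, for all characters. We also bound $\chi(g)$ in terms of the fixed points of $g$ on the nilpotent cone.
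\end{abstract}

\section{Introduction}

In \cite{ccc}, Cantarini, Carnovale and Costantini studied a conjugacy class $\gamma$ of a connected reductive group $G$ through the Weyl group element $w_\gamma$ whose Bruhat cell meets $\gamma$ in a dense subset. Chan, Lu and To \cite{clt} showed that $w_\gamma=w_0w_\Pi$, where $w_0$ is the longest element of the Weyl group and $w_\Pi$ is the longest element of the parabolic subgroup attached to a set $\Pi=\Pi(\gamma)$ of simple roots. Carnovale and Costantini \cite{cc} then proved that, on spherical unipotent classes, $w_\gamma$ computes the right inverse of Lusztig's map from Weyl group classes to unipotent classes. In exceptional types, Lusztig's construction \cite{L11} uses character values of finite groups to decide which cells a class meets. In this paper we go in the opposite direction and use $w_\gamma$ to estimate character values.

Let $G$ be defined over ${\mathbb F}_q$, with Frobenius map $F$. Many questions on products of conjugacy classes and on random walks depend on the following problem: given $g\in G^F$, find the least $e$ such that $|\chi(g)|\leq C\chi(1)^e$ for all irreducible characters $\chi$. Bezrukavnikov, Liebeck, Shalev and Tiep \cite{blst} obtained a bound of this form, often sharp, when the characteristic is good and the centralizer of $g$ lies in a proper split Levi subgroup. Taylor and Tiep \cite{tt} allowed non-split Levi subgroups when the centre is connected. These hypotheses exclude all unipotent elements. There are further bounds for elements of classical groups with small centralizer, see \cite{glt}. For arbitrary elements of quasisimple groups, Larsen and Tiep \cite{lt} proved the bound with $C=1$ and $e=1-\kappa\log|g^{G^F}|/\log|G^F|$, where $\kappa>0$ is a small absolute constant. To our knowledge, sharp exponents for arbitrary elements were not known.

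Let $\g_{\mathbb C}$ be the complex Lie algebra of the same type as $G$, and let $\lv_\Pi$ be its standard Levi subalgebra with simple roots $\Pi$. We set
$$\alpha_\Pi=\max_{\O}\frac{\dim(\overline\O\cap\lv_\Pi)}{\dim\O},$$
where $\O$ runs over the non-zero nilpotent orbits of $\g_{\mathbb C}$. This is the constant attached in \cite{blst} to a Levi subgroup. Here, however, the Levi subgroup comes from the Bruhat decomposition, so it is available for every element. Our main result is:

\medskip

\noindent{\bf Theorem}\;{\em There is a constant $C$, depending only on the rank of $G$, with the following property. If $g\in G^F$ lies in a class $\gamma$ with $w_\gamma=w_0w_\Pi$, then every irreducible character $\chi$ of $G^F$ satisfies
$$|\chi(g)|\leq C\,\chi(1)^{(1+\alpha_\Pi)/2}.$$}

There is no assumption on $g$, on the characteristic or on the centre. Let $\alpha_\Pi^{sp}$ be defined as $\alpha_\Pi$, using special orbits only. We prove a matching lower bound.

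\medskip

\noindent{\bf Theorem}\;{\em The bound holds on $\gamma$ with exponent $1/2$, over all finite fields of definition, if and only if $\gamma$ meets the open Bruhat cell. For every other class, the best exponent for unipotent characters is exactly $(1+\alpha_\Pi^{sp})/2$. In types $A$ and $E$ this is also the best exponent for all characters.}

\medskip

For example, in type $E_8$ the best exponent of a non-central class missing the open cell is $23/29$, $19/29$ or $17/29$, according as $\Pi$ has type $E_7$, $D_6$ or $D_4$. An analysis of the possible sets $\Pi$ gives a uniform statement.

\medskip

\noindent{\bf Corollary}\;{\em If $G$ is simple, then $|\chi(g)|\leq C\,\chi(1)^{1-\frac12\dim\gamma/\dim G}$ for all $g$ and $\chi$. The factor $\frac12$ cannot be replaced by a larger absolute constant.}

\medskip

The proof of the main result goes through character sheaves. Their stalks are estimated by combining two inequalities. The first is a lower bound for the codimension of $\gamma\cap ByB$ in $\gamma$, obtained by conjugating with one minimal parabolic subgroup at a time. The second is an upper bound for the degrees of Kazhdan--Lusztig polynomials, obtained from characteristic varieties.

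Our last result also gives exponents below $1/2$. Let ${\cal N}^*$ be the nilpotent cone in the dual of ${\rm Lie}(G)$, and let $\beta(g)$ be the maximum of $\dim X^g/\dim X$ over the non-zero closed $G$-stable cones $X\subseteq{\cal N}^*$.

\medskip

\noindent{\bf Theorem}\;{\em For all $g\in G^F$ and all $\chi$ we have $|\chi(g)|\leq C\,\chi(1)^{\beta(g)}$.}

\medskip

This extends the bounds of \cite{blst,tt} to all elements (see Remark~\ref{levi}). As in those papers, $C$ depends on the rank. Our results are therefore meant for large $q$, and they do not replace \cite{lt} when $q$ is fixed and the rank grows. We do not consider the Suzuki and Ree groups.

\section{Notation}

The group $G$ is connected reductive, not a torus, of rank $r$ over $k=\overline{\mathbb F}_p$, and $F$ is the Frobenius map of an ${\mathbb F}_q$-structure. The letters $c$ and $C$ denote positive constants depending only on $r$, and {\em bounded} means at most such a constant. Note that there are finitely many root data of rank $r$.

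We fix an $F$-stable Borel subgroup $B=TU$, with $T$ an $F$-stable maximal torus. We write $\Phi$, $\Delta$, $W$, $\ell$ for the roots, the simple roots, the Weyl group and its length function. We put $\B=G/B$, $N=\dim\B$, $\g={\rm Lie}(G)$, ${\mathfrak b}={\rm Lie}(B)$ and ${\cal N}^*=G\cdot{\mathfrak b}^\perp\subseteq\g^*$. For $\Pi\subseteq\Delta$ we use the symbols $\Phi_\Pi$, $W_\Pi$ and $N_\Pi=\ell(w_\Pi)$. The complex group with the same root datum is $G_{\mathbb C}$. We identify $\g_{\mathbb C}$ with its dual, and $\n\subset\g_{\mathbb C}$ is the sum of the positive root spaces.

For $g\in G$ and $y\in W$ let
$$Y_y(g)=\{xB\in\B~|~x^{-1}gx\in ByB\}.$$
These sets partition $\B$. If $\gamma$ is the class of $g$, the dense one is $Y_{w_\gamma}(g)$.

\begin{theorem}\label{clt}(\cite[Corollary 2.11, Lemmas 3.2, 3.5]{clt}) We have $w_\gamma=w_0w_\Pi$ for a subset $\Pi=\Pi(\gamma)$ of $\Delta$ which is fixed pointwise by $w_\gamma$.
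\end{theorem}

This holds in every characteristic, see \cite[Theorem 2.3]{cc}. The list of the possible sets $\Pi$ is recalled in Section 5.

\medskip

Sheaves have coefficients in $\overline{\mathbb Q}_l\simeq{\mathbb C}$, with $l\neq p$. For a complex $K$ on a smooth connected variety $M$ and $x\in M$ we put
$$t_x(K)=\dim M+\max\{i~|~{\cal H}^i_xK\neq0\}.$$
We denote by $SS(K)\subseteq T^*M$ the singular support and by $CC(K)$ the characteristic cycle. We refer to \cite{ks} over ${\mathbb C}$, to \cite{be,sa1} over $k$, and to \cite{uyz,ba} for $l$-adic coefficients. The theory over $k$ is needed only in Section 6. We identify $T^*G$ with $G\times\g^*$ by left translation.

Let $\L$ be a local system of rank one on $T$, of finite order prime to $p$. Let $W'_\L$ be its stabilizer in $W$, and let $W_\L$ be the Weyl group of the system of roots whose coroots pull $\L$ back to the trivial local system. Every $w\in W'_\L$ is uniquely a product $xz$, where $z\in W_\L$ and $x$ preserves the positive roots of this system. We write $a(w,\L)$ for the value at $z$ of Lusztig's $a$-function of $W_\L$. For trivial $\L$ we omit it from the notation; thus $a(1)=0$ and $a(w_0)=N$.

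For $w\in W'_\L$, let $\L_w$ be the pull-back of $\L$ along $BwB\to T$, $u\dot wtu'\mapsto t$, and let $\P_{w,\L}$ be the corresponding simple perverse sheaf on $G$. Its cohomology sheaves on $ByB$ vanish unless $y\in wW_\L$. They are then sums of copies of $\L_y$, with multiplicities given by the Kazhdan--Lusztig polynomials of $W_\L$ (\cite[Theorem 1.24]{L84}). The same data define a perverse sheaf $\P^{\mathbb C}_{w,\L}$ on $G_{\mathbb C}$, with the same multiplicities.

\begin{theorem}\label{orbit}(\cite{bb,jo,bv1,bv2}) There is a nilpotent orbit $\O_{w,\L}\subset\g_{\mathbb C}$, of dimension $2(N-a(w,\L))$, such that $SS(\P^{\mathbb C}_{w,\L})\subseteq G_{\mathbb C}\times\overline{\O_{w,\L}}$. For trivial $\L$:
\begin{enumerate}
\item $w\mapsto\O_w$ induces a bijection from two-sided cells to special orbits;
\item $\O_{w_0w}={\sf d}(\O_w)$, where ${\sf d}$ is the Lusztig--Spaltenstein duality;
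\item for $z\in W_\Pi$, the orbit $\O_z$ is induced from the orbit attached to $z$ in $\lv_\Pi$.
\end{enumerate}
\end{theorem}
\pf By Beilinson--Bernstein localization, $\P^{\mathbb C}_{w,\L}$ corresponds to a simple highest weight module with regular infinitesimal character and integral Weyl group $W_\L$. By \cite{bb}, the moment map sends the characteristic variety into the associated variety of the annihilator. The latter is an orbit closure by \cite{jo}. Its dimension is given by \cite{bv1}, see also \cite[5.27]{L84}. For the three properties see \cite[\S3 and Appendix]{bv2}.\hfill$\Box$

\bigskip

The sheaf $\P_{w,\L}$ is equivariant for conjugation by $B$. It therefore defines a perverse sheaf $\widetilde\P_{w,\L}$ on $G\times\B$, whose stalk at $(g,xB)$ is the stalk of $\P_{w,\L}[N]$ at $x^{-1}gx$. Its direct image $K_{w,\L}$ on $G$ is a sum of shifts of simple perverse sheaves. Those which occur for some $w\in W'_\L$ form the set $\widehat G_\L$ of character sheaves attached to $\L$.

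\begin{theorem}\label{cs}(\cite{CS,L12}) The cardinality of $\widehat G_\L$ is bounded. Each $A\in\widehat G_\L$ has an integer $D(A)\geq0$ attached to it, and:
\begin{enumerate}
\item if a shift of $A$ is a summand of $K_{w,\L}$, then $D(A)\leq N-a(w,\L)$;
\item there is $w\in W'_\L$ such that $D(A)=N-a(w,\L)$ and $A[-a(w,\L)]$ is a summand of $K_{w,\L}$;
\item the $F$-stable character sheaves have Weil structures, pure of weight $\dim G$, whose characteristic functions $\chi_A$ are an orthonormal basis of the class functions on $G^F$.
\end{enumerate}
\end{theorem}
\pf The first assertion follows from the classification \cite[23.1]{CS}. In \cite[\S16]{CS} a two-sided cell of $W'_\L$ is attached to $A$, and $N-D(A)$ is its $a$-value. Statements 1 and 2 follow from \cite[\S14, 16.6]{CS}. Indeed, the graded multiplicity of $A$ in $K_{w,\L}$ is, up to sign, the value on the Kazhdan--Lusztig element $C'_w$ of a non-zero combination of the Hecke algebra characters belonging to that cell, and the leading coefficients of these characters are linearly independent functions on the cell. Statement 3 is in \cite[\S25]{CS}. The restrictions on $p$ made in \cite{CS} are removed in \cite{L12}.\hfill$\Box$

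\bigskip

We let $I_{\L,d}$ be the span of the functions $\chi_A$ with $A\in\widehat G_\L$ stable under $F$ and $D(A)\leq d$.

\begin{theorem}\label{shoji}(\cite{sh,L84}) Assume that the centre of $G$ is connected. For every irreducible character $\chi$ of $G^F$ there are $\L$ and $d$ such that $\chi\in I_{\L,d}$ and $\chi(1)\geq cq^d$. If $\chi$ is unipotent, $\L$ is trivial.
\end{theorem}
\pf By \cite[4.23--4.26]{L84}, $\chi$ is a combination of the almost characters of its family. Shoji proved that these are multiples of the $\chi_A$ with $A$ in the corresponding family. By \cite{L12} this holds for all $p$, see \cite[\S2.7]{gm}. If $d$ is the common value of $D(A)$ on the family, then $\chi(1)$ is a polynomial in $q$ of degree $d$. Up to a bounded denominator it is a product of cyclotomic polynomials and a power of $q$.\hfill$\Box$

\section{Stalks of character sheaves}

We start with a consequence of the standard theory of non-characteristic restriction. It holds over ${\mathbb C}$ and over $k$.

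\begin{lemma}\label{stalk}Let $\P$ be a perverse sheaf on a smooth connected variety $M$. Then $t_x(\P)\leq\dim(SS(\P)\cap T^*_xM)$ for all $x$ in its support.
\end{lemma}
\pf Let $j$ be the codimension of the cone $SS(\P)\cap T_x^*M$ in $T^*_xM$. Some linear subspace of dimension $j$ meets this cone only at $0$. We choose a smooth subvariety $i\colon Z\to M$ through $x$ having this subspace as conormal space. Near $x$, the map $i$ is non-characteristic, so $i^*\P[-j]\simeq i^!\P[j]$ (\cite[5.4.13]{ks}, \cite[8.13]{sa1}). As $Z$ is locally defined by $j$ equations, the first complex lies in perverse degrees $\geq0$ and the second in degrees $\leq0$. Hence $i^*\P[-j]$ is perverse, and ${\cal H}^n_x\P=0$ for $n>-j$.\hfill$\Box$

\bigskip

The next lemma is the point where $w_\gamma$ enters. Raising a subvariety by a minimal parabolic subgroup is a classical device \cite{rs}; compare also \cite[Lemma 2.2]{cc}.

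\begin{lemma}\label{chain}Let $f\colon W\to{\mathbb Z}$ satisfy $|f(sy)-f(y)|\leq1$ and $|f(ys)-f(y)|\leq1$ for all $y\in W$ and all simple reflections $s$. If $g\in\gamma$ and $Y_y(g)\neq\emptyset$, then
$$f(y)\leq f(w_\gamma)+2\,{\rm codim}_\B Y_y(g).$$
\end{lemma}
\pf For an irreducible closed subset $Z$ of $\B$, let $y(Z)$ be the element $y$ such that $Z\cap Y_y(g)$ is dense in $Z$. We show that $f(y(Z))\leq f(w_\gamma)+2\,{\rm codim}\,Z$ by induction on the codimension. For $Z=\B$ we have $y(Z)=w_\gamma$.

Let $Z\neq\B$ and $y=y(Z)$. The minimal parabolic subgroups $Q_s$ generate $G$. So, for some $s$, the set $Z$ is not a union of fibres of $\pi\colon\B\to G/Q_s$. Then $Z'=\pi^{-1}\pi(Z)$ is closed and irreducible, of dimension $\dim Z+1$. A general point of $Z'$ has the form $xhB$, with $xB\in Y_y(g)$ and $h\in Q_s$. Since $h^{-1}x^{-1}gxh\in Q_syQ_s$, we get $y(Z')\in\{y,sy,ys,sys\}$. Thus $f(y)\leq f(y(Z'))+2$.\hfill$\Box$

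\begin{proposition}\label{key}Let $g\in\gamma$ and $\Pi=\Pi(\gamma)$. For every $A\in\widehat G_\L$ we have
$$t_g(A)\leq(1+\alpha_\Pi)D(A).$$
If $\L$ is trivial, $\alpha_\Pi$ may be replaced by $\alpha_\Pi^{sp}$.
\end{proposition}
\pf Choose $w$ as in Theorem~\ref{cs} (2), and put $a=a(w,\L)$, $\P=\P_{w,\L}$ and $\O=\O_{w,\L}$. Then $\dim\O=2D(A)$. For $y\in W$ let
$$f(y)=\dim(\overline\O\cap\n\cap{\rm Ad}(\dot y^{-1})\n).$$

The singular support of $\P^{\mathbb C}$ is contained in the union of the conormal bundles of the Bruhat cells. The conormal space at $\dot y$ is $\n\cap{\rm Ad}(\dot y^{-1})\n$. By Theorem~\ref{orbit} and Lemma~\ref{stalk} over ${\mathbb C}$,
\begin{equation}\label{kl}
t_{\dot y}(\P)=t_{\dot y}(\P^{\mathbb C})\leq f(y).
\end{equation}

The spaces ${\rm Ad}(\dot y^{-1})\n$ and ${\rm Ad}(\dot y^{-1}\dot s)\n$ have a common hyperplane, and cutting a closed cone by a hyperplane lowers its dimension by at most $1$. Hence $|f(sy)-f(y)|\leq1$. Moreover $f(y)=f(y^{-1})$, so Lemma~\ref{chain} applies to $f$.

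The positive roots which remain positive under $w_\gamma$ are those of $\Phi_\Pi$. A nilpotent orbit of $\lv_\Pi$ meets $\n\cap\lv_\Pi$ in half its dimension \cite{sp}. Therefore
\begin{equation}\label{top}
f(w_\gamma)=\tfrac12\dim(\overline\O\cap\lv_\Pi)\leq\alpha_\Pi D(A).
\end{equation}

The stalk of $K_{w,\L}$ at $g$ is the cohomology of $\{g\}\times\B$ with coefficients in $\widetilde\P_{w,\L}$. On $Y_y(g)$ this complex lies in degrees at most $t_{\dot y}(\P)-\dim G-N$. We filter by the sets $Y_y(g)$ and use (\ref{kl}) and Lemma~\ref{chain}:
$$\begin{array}{rl}
t_g(A)+a\leq t_g(K_{w,\L})&\leq\max_y\big(2\dim Y_y(g)+t_{\dot y}(\P)-N\big)\\[2pt]
&\leq N+\max_y\big(f(y)-2\,{\rm codim}_\B Y_y(g)\big)\\[2pt]
&\leq N+f(w_\gamma).
\end{array}$$
Since $N-a=D(A)$, the statement follows from (\ref{top}). For trivial $\L$ the orbit $\O$ is special.\hfill$\Box$

\begin{lemma}\label{betti}The total dimension of $H^*_c(Y_y(g))$ is bounded. So is the total dimension of any stalk of a character sheaf.
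\end{lemma}
\pf By the filtration just used, and since the multiplicities in $\P_{w,\L}$ are bounded, it is enough to bound the cohomology with compact support of $Y_y(g)$ with coefficients in the local system induced by $\L_y$. We intersect with the Schubert cells $U_v\dot vB/B$, where $U_v\subseteq U$ is the usual product of $\ell(v)$ root subgroups. Each piece is isomorphic to
$$\{(x,u,t,u')\in U_v\dot v\times U_y\times T\times U~|~x^{-1}gx=u\dot ytu'\}.$$
This affine variety is given by a bounded number of equations of bounded degree. The local system is a tensor product of Kummer sheaves in the coordinates of $t$. For such data, \cite[Theorem 12]{ka} gives a bound which is independent of $p$ and of the Kummer sheaves.\hfill$\Box$

\section{Character values}

We first remove the assumption on the centre in Theorem~\ref{shoji}. The compatibility of convolution with cells used below is the one underlying Lusztig's truncated convolution \cite{L15}.

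\begin{lemma}\label{centre}Theorem~\ref{shoji} holds for every $G$.
\end{lemma}
\pf We claim that $I_{\L,d}$ is an ideal for the convolution of class functions. Let $*$ be the convolution of complexes on $G$, defined with compact supports. By Theorem~\ref{cs} (3), it suffices to prove the following: if $A\in\widehat G_\L$ and $A'$ is any character sheaf, then each simple perverse constituent $A''$ of $A'*A$ lies in $\widehat G_\L$ and satisfies $D(A'')\leq D(A)$.

Consider the Hecke category of complexes on $G$ which are $(B,\L)$-equivariant on both sides, with its convolution $\star$ over $B$. Its simple objects are the $\P_{x,\L}$ for $x\in W'_\L$, its unit is $\P_{1,\L}$ up to shift, and the simple objects multiply as the Kazhdan--Lusztig basis of the Hecke algebra of $W'_\L$ (\cite[\S4]{ms}). Let $\Gamma$ be the induction from $B$-equivariant to $G$-equivariant complexes for conjugation, so that $K_{w,\L}=\Gamma(\P_{w,\L})$. Since $A'$ is $G$-equivariant, we have, up to shift,
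$$A'*K_{w,\L}\simeq\Gamma(A'*\P_{w,\L})\simeq\Gamma\big((A'*\P_{1,\L})\star\P_{w,\L}\big).$$
The complex $A'*\P_{1,\L}$ lies in the Hecke category. Hence the constituents $\P_{x,\L}$ of the last argument of $\Gamma$ satisfy $a(x,\L)\geq a(w,\L)$. We now take $w$ as in Theorem~\ref{cs} (2) and apply Theorem~\ref{cs} (1). This proves the claim.

Let $G\subseteq\widetilde G$ be a regular embedding, with $\widetilde G$ of rank at most $2r$ and with connected centre. Let $\widetilde\chi$ be an irreducible character of $\widetilde G^F$ lying over $\chi$, chosen unipotent if $\chi$ is so. Theorem~\ref{shoji} gives $\widetilde\chi\in I_{\widetilde\L,d}$ and $\widetilde\chi(1)\geq cq^d$. The ratio $\widetilde\chi(1)/\chi(1)$ is at most $|\widetilde G^F:G^FZ(\widetilde G)^F|$, which is bounded.

Let $\L$ be the restriction of $\widetilde\L$ to $T$. Then $W_\L=W_{\widetilde\L}$, and $K_{w,\widetilde\L}$ restricts on $G$ to a shift of $K_{w,\L}$. By Theorem~\ref{cs} (1) and (2), the restriction of $\widetilde\chi$ to $G^F$ lies in $I_{\L,d}$. An ideal for convolution which contains a character contains its irreducible constituents. So $\chi\in I_{\L,d}$.\hfill$\Box$

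\begin{lemma}\label{transfer}Let $g\in G^F$ and $0\leq e\leq1$. Let $\chi$ and $\L$ be as in Lemma~\ref{centre}. If $t_g(A)\leq2eD(A)$ for all $A\in\widehat G_\L$, then $|\chi(g)|\leq C\chi(1)^e$.
\end{lemma}
\pf Write $\chi=\sum c_A\chi_A$, with $A\in\widehat G_\L$ and $D(A)\leq d$. The number of terms is bounded, and $|c_A|\leq1$ by orthonormality. Since $A$ is pure of weight $\dim G$, the eigenvalues of Frobenius on ${\cal H}^i_gA$ have absolute value at most $q^{(i+\dim G)/2}$. By Lemma~\ref{betti}, $|\chi_A(g)|\leq Cq^{t_g(A)/2}\leq Cq^{ed}$. Finally, $\chi(1)\geq cq^d$.\hfill$\Box$

\bigskip

Proposition~\ref{key} and Lemma~\ref{transfer} together give our main result.

\begin{theorem}\label{main}Let $g\in\gamma\cap G^F$ and $\Pi=\Pi(\gamma)$. Every irreducible character $\chi$ of $G^F$ satisfies
$$|\chi(g)|\leq C\chi(1)^{(1+\alpha_\Pi)/2}.$$
If $\chi$ is unipotent, $\alpha_\Pi$ may be replaced by $\alpha^{sp}_\Pi$.
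\end{theorem}

We now show that the second bound is attained at every element of $\gamma$, provided that $\Pi\neq\emptyset$.

\begin{theorem}\label{sharp}Assume that $F$ is split and that $q$ is larger than a constant depending on $r$. Let $g\in\gamma\cap G^F$, with $\Pi=\Pi(\gamma)\neq\emptyset$. Then some non-trivial unipotent character $\chi$ satisfies
$$|\chi(g)|\geq c\,\chi(1)^{(1+\alpha^{sp}_\Pi)/2}.$$
\end{theorem}
\pf The regular orbit shows that $\alpha^{sp}_\Pi>0$. Choose a special orbit $\O\neq0$ and a nilpotent orbit $\O'$ of $\lv_\Pi$ such that $\O'\subseteq\overline\O$ and $\dim\O'=\alpha^{sp}_\Pi\dim\O$.

Let ${\sf d}_\Pi$ be the duality for $\lv_\Pi$. The orbit ${\sf d}_\Pi^2(\O')$ is special and contains $\O'$ in its closure. Let $z\in W_\Pi$ be a distinguished involution \cite{L87} in the corresponding two-sided cell. Then
\begin{equation}\label{duflo}
2\deg P_{1,z}=\ell(z)-a(z),\qquad N_\Pi-a(z)\geq\tfrac12\dim\O'>0.
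\end{equation}
Put $w=w_\gamma z=w_0(w_\Pi z)$. By Theorem~\ref{orbit}, and since duality exchanges induction and inclusion (\cite[8.3.1]{cm}),
$$\O_w={\sf d}\big({\rm Ind}\,{\sf d}_\Pi(\O')\big)={\sf d}^2(G_{\mathbb C}\cdot\O')\subseteq\overline\O.$$
Thus $N-a(w)\leq\frac12\dim\O$. As $w_\gamma$ is the shortest element of $w_0W_\Pi$, we also have $\ell(w)=N-N_\Pi+\ell(z)$ and $P_{w_\gamma,w}=P_{1,z}$.

Decompose ${\mathbb C}[\B^F]=\bigoplus_E\rho_E\otimes E$ under $G^F$ and the Hecke algebra. As in \cite[1.2]{L11}, we have $|Y_y(g)^F|=\sum_E{\rm tr}(T_y,E)\rho_E(g)$. For the Kazhdan--Lusztig element $C'_w$ this gives
$$\sum_E{\rm tr}(C'_w,E)\rho_E(g)=q^{-\ell(w)/2}\sum_{y\leq w}P_{y,w}(q)\,|Y_y(g)^F|.$$
All terms on the right are non-negative. By Lemma~\ref{betti}, $|Y_y(g)^F|\leq Cq^{N-1}$ for $y\neq w_\gamma$, so $|Y_{w_\gamma}(g)^F|\geq q^N/2$ for large $q$. By (\ref{duflo}), the term $y=w_\gamma$ is then at least $\frac12q^{(N+N_\Pi-a(z))/2}$.

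Let $D_E$ be the degree of $\rho_E(1)$ as a polynomial in $q$. For the basis $(C'_x)$, the module $E$ belongs to a two-sided cell with $a$-value $N-D_E$. Hence $|{\rm tr}(C'_w,E)|\leq Cq^{(N-D_E)/2}$, and this trace vanishes unless $D_E\leq N-a(w)$ (\cite[Chapter 5]{L84}). So there is $E$ with $D_E\leq\frac12\dim\O$ and
$$|\rho_E(g)|\geq c\,q^{(D_E+N_\Pi-a(z))/2}.$$
By (\ref{duflo}), $N_\Pi-a(z)\geq\alpha_\Pi^{sp}D_E$, which gives the required inequality. Since $N_\Pi-a(z)>0$, the character $\rho_E$ is not trivial for large $q$.\hfill$\Box$

\begin{corollary}\label{half}For a conjugacy class $\gamma$ the following are equivalent:
\begin{enumerate}
\item $\gamma\cap Bw_0B\neq\emptyset$;
\item there is a constant $C'$ such that $|\chi(g)|\leq C'\chi(1)^{1/2}$ for all $n\geq1$, all $g\in\gamma\cap G^{F^n}$ and all irreducible characters $\chi$ of $G^{F^n}$.
\end{enumerate}
\end{corollary}
\pf The first condition means that $\Pi(\gamma)=\emptyset$. Since $\alpha_\emptyset=0$, it implies the second by Theorem~\ref{main}. If $\Pi(\gamma)\neq\emptyset$, we apply Theorem~\ref{sharp} to a fixed $g\in\gamma$ and to large, sufficiently divisible $n$. The degrees of the non-trivial unipotent characters tend to infinity with $n$, so the second condition fails.\hfill$\Box$

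\section{The exponents}

In order to compare $\alpha_\Pi$ with $\dim\gamma$ we need an upper bound for $\dim\gamma$ in terms of $w_\gamma$. Let $Q=LU_Q$ be the standard parabolic subgroup attached to $\Pi=\Pi(\gamma)$, and let $L'$ be the derived group of $L$. Let $N_\Pi^\perp$ be the number of roots $\delta$ of $U_Q$ such that $\eta-\delta\notin\Phi$ for all $\eta\in\Phi_\Pi$. Such roots are orthogonal to $\Pi$. For spherical classes, statements similar to the following one appear in \cite{ccc}.

\begin{lemma}\label{commute}The group $L'$ centralizes every element of $\gamma\cap\dot w_\gamma Q$, and
$$\dim\gamma\leq b(\Pi):=(N-N_\Pi)+(r-|\Pi|)+N_\Pi^\perp.$$
\end{lemma}
\pf Put $w=w_\gamma$. By Theorem~\ref{clt} we may choose $\dot w$ commuting with $L'$. On the open set $U_Q^-LU_Q$, let $\lambda_0$ be the projection to the adjoint group $L_{ad}$. On $\Omega=\dot wU_Q^-LU_Q=U_Q\dot wLU_Q$ put $\lambda(x)=\lambda_0(\dot w^{-1}x)$. The map $\lambda$ is equivariant for conjugation by $L'$.

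We have $\gamma\subseteq\overline{BwB}$, and $w$ is the shortest element of $wW_\Pi$, so $\gamma\cap\Omega\subseteq BwB$. Hence $\lambda(\gamma\cap\Omega)$ is contained in a Borel subgroup of $L_{ad}$. By equivariance it is contained in all of them, so it is trivial. An element of $\gamma\cap\dot wQ$ is thus of the form $x=\dot wzu$, with $z\in Z(L)$ and $u\in U_Q$.

For $v\in U_Q^-$ we have $v^{-1}xv=\dot wz\,v_1uv$, where $v_1=(\dot wz)^{-1}v^{-1}\dot wz\in U_Q$. So $\lambda_0(v_1uv)=1$ for $v$ near $1$. Since $\lambda_0(v'u)=1$ for all $v'\in U_Q$, differentiation at $v=1$ gives
$$d\lambda_0\big({\rm Ad}(u)\,{\rm Lie}(U_Q^-)\big)=0.$$
For $\eta\in\Phi_\Pi$, let $e_\eta^*\in\g^*$ be the coordinate along the root vector $e_\eta$. We have shown that $e^*_\eta\circ{\rm Ad}(u)$ vanishes on ${\rm Lie}(U_Q^-)$. It agrees with $e_\eta^*$ on ${\rm Lie}(Q)$. So $u$ lies in the subgroup $H$ of $U_Q$ fixing all these $e_\eta^*$.

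The group $H$ is closed and normalized by $T$, hence it is the product of the root subgroups $U_\delta$ which it contains (\cite[14.4]{bo}). Suppose that $U_\delta\subseteq H$ and $\eta-\delta\in\Phi$ for some $\eta\in\Phi_\Pi$. Let $j\geq1$ be maximal with $\eta-j\delta\in\Phi$. The coefficient of $e_\eta$ in ${\rm Ad}(x_\delta(1))e_{\eta-j\delta}$ is $\pm1$, a contradiction. Therefore $H$ commutes with $L'$, and $\dim H\leq N_\Pi^\perp$.

This proves the first assertion. The second follows because every element of the dense subset $\gamma\cap\Omega$ of $\gamma$ is conjugate under $U_Q$ to an element of $\dot wZ(L)H$.\hfill$\Box$

\begin{proposition}\label{values}Let $G$ be simple and $\Pi=\Pi(\gamma)$. Then
$$\dim\gamma\leq(1-\alpha_\Pi)\dim G.$$
In types $A$ and $E$ we have $\alpha_\Pi=\alpha_\Pi^{sp}$.
\end{proposition}
\pf If $\Pi=\emptyset$ there is nothing to prove. If $\Pi=\Delta$, the class is central. For the other sets in the list of \cite[Lemma 3.5]{clt} we show that $b(\Pi)\leq(1-\alpha_\Pi)\dim G$. This statement involves only $\g_{\mathbb C}$.

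In the classical types $A_n$, $B_n$ ($n\geq3$), $C_n$ ($n\geq2$), $D_n$ ($n\geq4$), let $V$ be the natural module and $m=\dim V$. The list reads as follows. There is a decomposition $V=V_1\oplus V_2$, orthogonal outside type $A$, with $\dim V_1=2t$ and $\dim V_2=m'$. The derived algebra of $\lv_\Pi$ is that of the classical algebra $\g(V_2)$, to which one may add, outside type $A$ and for even $t$, the block diagonal subalgebra ${\mathfrak{sl}}_2^{\,t/2}\subseteq{\mathfrak{gl}}_t\subseteq\g(V_1)$.

Let $x=x_1+x_2$ be a non-zero nilpotent element of $\lv_\Pi$, with $x_i\in\g(V_i)$. Let $d_L$ and $d_G$ be the dimensions of its orbits in $\lv_\Pi$ and in $\g_{\mathbb C}$, so that $\alpha_\Pi$ is the maximum of $d_L/d_G$. Let $\rho$ be the rank of $x_2$, and let $d_2$ be the dimension of its orbit in $\g(V_2)$. We use the dimension formulas in \cite[6.1.4]{cm}.

\smallskip

{\em Type $A$.} Here $x_1=0$, $d_L=d_2\leq2\rho(m'-1)$ and $d_G=d_2+4t\rho$. The inequality is an equality for $\rho=1$. So
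\begin{equation}\label{typeA}
\alpha_\Pi=\frac{m'-1}{m-1},
\end{equation}
and $b(\Pi)=2tm\leq2t(m+1)=(1-\alpha_\Pi)\dim G$. All orbits are special.

\smallskip

{\em Types $B$, $C$, $D$.} Put $\epsilon=1$ in the symplectic case and $\epsilon=-1$ in the orthogonal case. The element $x_1$ has square zero and rank $j\leq t$. We have
$$d_L=j+d_2,\qquad d_G=j(2t-j+\epsilon)+d_2+R,\qquad d_2\leq\rho(m'-1+\epsilon),$$
where $R$ is the rank of $x$ on $V_1\otimes V_2$. Degenerating $x_1$ or $x_2$ to $0$ gives $R\geq2t\rho$ and $R\geq jm'$. If $m'\geq2$, then
$$\begin{array}{rl}
m'(d_G-d_L)&\geq m'j(t+\epsilon-1)+(1-\epsilon)R+(m'-1+\epsilon)R\\[2pt]
&\geq m'jt+2td_2\;\geq\;2td_L.
\end{array}$$
If $m'\leq1$, then $x_2=0$ and $d_G=j(m-j+\epsilon)$. Hence
\begin{equation}\label{typeBCD}
\alpha_\Pi\leq\frac{m'}m\quad(m'\geq2),\qquad\alpha_\Pi=\frac1{m-t+\epsilon}\quad(m'\leq1).
\end{equation}
Suppose that $\g(V_2)$ is not abelian. Without the factors ${\mathfrak{sl}}_2$ one finds $b(\Pi)=t(m+\epsilon)$, which equals $(1-m'/m)\dim G$. Adding these factors does not increase $b(\Pi)$. Suppose now that $\g(V_2)$ is abelian. Then $N_\Pi=|\Pi|=t/2$, $N_\Pi^\perp\leq t/2$ and $r\leq t+1$. So $b(\Pi)\leq\frac12(\dim G+1)\leq\frac23\dim G$, while (\ref{typeBCD}) gives $\alpha_\Pi\leq1/3$.

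\smallskip

{\em Exceptional types.} The values of $\alpha_\Pi$ are read from the tables in \cite[8.4]{cm}; compare \cite[Theorem 1.7]{blst}. In type $G_2$ the set $\Pi$ has one element, and $b(\Pi)\leq7$. In type $F_4$ it has type $B_2$, $B_3$ or $C_3$, and $b(\Pi)\leq24$. In both cases $\alpha_\Pi\leq1/2$. In type $E$ the data are as follows, where $\O$ is an orbit at which the maximum is attained.
$$\begin{array}{c|c|c|c|c}
G&\Pi&\alpha_\Pi&\O&b(\Pi)\\ \hline
E_6&A_5&1/2&2A_1&23\\
&A_3&3/11&A_1&35\\ \hline
E_7&D_6&5/9&(3A_1)''&35\\
&D_4+A_1&5/17&A_1&54\\
&D_4&5/17&A_1&57\\
&(3A_1)''&1/9&(3A_1)''&76\\ \hline
E_8&E_7&17/29&A_1&59\\
&D_6&9/29&A_1&94\\
&D_4&5/29&A_1&124
\end{array}$$
The inequality holds in each row, and all these orbits are special.\hfill$\Box$

\bigskip

Together with Theorems~\ref{main} and \ref{sharp} and Corollary~\ref{half}, this proves the second theorem of the Introduction.

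\begin{corollary}\label{dim}Let $G$ be simple and $g\in\gamma\cap G^F$. Then
$$|\chi(g)|\leq C\chi(1)^{1-\frac12\dim\gamma/\dim G}$$
for every irreducible character $\chi$. No absolute constant larger than $\frac12$ has this property.
\end{corollary}
\pf The bound follows from Theorem~\ref{main} and Proposition~\ref{values}. For a transvection in $SL_m$ we have $\dim\gamma/\dim G=2/(m+1)$. Its best exponent is $1-1/(m-1)$ for $m\geq4$, by (\ref{typeA}) and Theorem~\ref{sharp}. Now let $m$ tend to infinity.\hfill$\Box$

\bigskip

For a linear map $g$, let ${\rm supp}(g)$ be the codimension of a largest eigenspace.

\begin{corollary}\label{support}Let $G$ be $SL(V)$, $Sp(V)$ or $SO(V)$, with $m=\dim V\geq4$. In the orthogonal case assume that $m\geq7$, and that $p\neq2$ if $m$ is odd. Then $|\chi(g)|\leq C\chi(1)^e$ for all $g\in G^F$ and all $\chi$, where
$$e=\max\Big(1-\frac{{\rm supp}(g)}m,\;\frac12+\frac1{m-2}\Big).$$
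\end{corollary}
\pf We keep the notation of the proof of Proposition~\ref{values}, now over $k$, and we may assume that $g$ is not central. If $\Pi=\emptyset$ or $\g(V_2)$ has no roots, then $\alpha_\Pi\leq2/(m-2)$. Otherwise $(1+\alpha_\Pi)/2\leq1-t/m$ by (\ref{typeA}) and (\ref{typeBCD}), so it is enough to show that ${\rm supp}(g)\leq t$.

The $L'$-module $V_2$ is irreducible and occurs once in $V$. By Lemma~\ref{commute}, the elements of $\gamma\cap\dot w_\gamma Q$ act on it by scalars. Let $V_+\supset V_2$ be the $Q$-stable subspace of codimension $t$. It follows that some eigenspace $E$ of $g$ has the following property: for general $x\in G$, the space $E\cap xV_+$ contains a translate of $V_2$. We apply Kleiman's theorem on general translates in ${\mathbb P}(V)$, or in the quadric in the orthogonal case, where neither $E$ nor $V_+$ is totally singular. It gives $\dim E-t\geq m'$, that is, ${\rm codim}\,E\leq t$.\hfill$\Box$

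\bigskip

The usual applications now extend to arbitrary conjugacy classes. We record one of them, which was obtained in \cite{blst} for the elements considered there.

\begin{corollary}Fix an integer $n$ and a type of simple simply connected group $G$, with Coxeter number $h$. Let $g_i\in\gamma_i\cap G^F$ for $1\leq i\leq n$, and put $\sigma=\frac12\sum_i(1-\alpha_{\Pi(\gamma_i)})$, so that $\sigma\geq\sum_i\dim\gamma_i/(2\dim G)$.
\begin{enumerate}
\item If $\sigma>1+1/h$, the total variation distance between the product of independent random conjugates of the $g_i$ and the uniform distribution tends to $0$ as $q\to\infty$.
\item If $\sigma>2+2/h$ and $q$ is large, the product of the $G^F$-classes of the $g_i$ is $G^F$.
\end{enumerate}
\end{corollary}
\pf Let $\mu$ be the density of the product with respect to the uniform distribution. By the Frobenius formula and Theorem~\ref{main},
$$\|\mu-1\|_2^2\leq C^{2n}\sum_{\chi\neq1}\chi(1)^{2-2\sigma},\qquad\|\mu-1\|_\infty\leq C^n\sum_{\chi\neq1}\chi(1)^{2-\sigma}.$$
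There are finitely many possible values of $\sigma$, and $\sum_{\chi\neq1}\chi(1)^{-s}$ tends to $0$ for $s>2/h$ by \cite[Theorem 1.1]{ls}.\hfill$\Box$

\section{Fixed points on the nilpotent cone}

Character sheaves have nilpotent singular support. This is due to Ginzburg \cite{gi} and to Mirkovi\'c and Vilonen \cite{mv} over ${\mathbb C}$, and to Psaromiligkos \cite{ps} in positive characteristic. We need a quantitative version over $k$, which we obtain from Theorem~\ref{orbit} by specializing characteristic cycles.

Singular support commutes with smooth pull-back and satisfies the usual estimate for proper direct images \cite{be}. We also use the following facts, which hold over ${\mathbb C}$ as well.
\begin{enumerate}
\item[(a)] $CC$ is additive. For a perverse sheaf it is an effective cycle with support $SS$ (\cite[5.14]{sa1}).
\item[(b)] Let $\bigcup D_i$ be a divisor with simple normal crossings in a smooth variety $M$. The extension by zero of a tame local system of rank one on its complement has characteristic cycle $(-1)^{\dim M}\sum_I[T^*_{D_I}M]$, where $D_I=\bigcap_{i\in I}D_i$ (\cite[7.14]{sa1}).
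\item[(c)] Let $\varphi\colon M'\to M$ be a map of smooth projective varieties. If the direct image of $SS(K)$ in $T^*M$ has dimension at most $\dim M$, then $CC(\varphi_*K)=\varphi_!CC(K)$. Here $\varphi_!$ is the Gysin pull-back to $M'\times_MT^*M$ followed by the push-forward to $T^*M$ (\cite[Theorem 2.2.5]{sa2}).
\end{enumerate}

\begin{proposition}\label{cone}For every character sheaf $A$ there is a closed $G$-stable cone $X\subseteq{\cal N}^*$, of dimension $2D(A)$, such that $SS(A)\subseteq G\times X$.
\end{proposition}
\pf Let $A\in\widehat G_\L$ and choose $w$ as in Theorem~\ref{cs} (2). We regard $G$ as the fibre over $k$ of a split group scheme over ${\mathbb Z}_{(p)}$. The orbit $\O_{w,\L}$ is defined over ${\mathbb Q}$. Let $X$ be the fibre over $k$ of its closure in the dual of the Lie algebra of this scheme. It is a closed $G$-stable cone, of dimension $2D(A)$ by flatness. It lies in ${\cal N}^*$ because $G\times^B{\mathfrak b}^\perp\to\g^*$ is proper over ${\mathbb Z}_{(p)}$.

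We first show that $SS(\P_{w,\L})\subseteq G\times X$. All sheaves involved descend to $G/U$. This variety is open in the smooth projective variety $M=G\times^B\overline T$, where $\overline T=({\mathbb P}^1)^r$. The group $B\times T$ has finitely many orbits on $M$, with smooth orbit maps. Hence the zero fibre $\Lambda\subset T^*M$ of its moment map has dimension $\dim M$, both over $k$ and over ${\mathbb C}$.

For $y\in W'_\L$, let $S_y$ be the extension by zero of $\L_y$ from $ByB/U$ to $M$. A reduced expression $y=s_1\cdots s_n$ gives a Bott--Samelson map
$$\varphi\colon M'=Q_{s_1}\times^B\cdots\times^BQ_{s_n}\times^B\overline T\longrightarrow M.$$
The variety $M'$ contains $ByB/U$ as the complement of a divisor $\bigcup D_i$ with simple normal crossings. The map $\varphi$ is $B\times T$-equivariant and the $D_I$ are stable, so the direct images of their conormal bundles lie in $\Lambda$. By (b) and (c),
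$$CC(S_y)=(-1)^{\dim M'}\varphi_!\sum_I[T^*_{D_I}M'],$$
both over $k$ and over ${\mathbb C}$.

Now $M$, $M'$ and the $D_I$ are smooth over ${\mathbb Z}_{(p)}$. Specialization commutes with Gysin maps and with proper push-forward (\cite[20.3]{fu}). So the cycle $CC(S_y)$ on $\Lambda$ over $k$ is the specialization of the one in characteristic zero. In the Grothendieck group of $G/U$, the class of $\P_{w,\L}$ is a combination of the classes of the $S_y$, with the same coefficients as $\P^{\mathbb C}_{w,\L}$. Thus $CC(\P_{w,\L})$ is the specialization of $CC(\P^{\mathbb C}_{w,\L})$. By (a) and Theorem~\ref{orbit}, $SS(\P_{w,\L})\subseteq G\times X$.

On $G\times G$, the pull-back of $\widetilde\P_{w,\L}$ agrees up to shift with the pull-back of $\P_{w,\L}$ along the smooth map $(g,x)\mapsto x^{-1}gx$. As $X$ is $G$-stable, the component along $G$ of any covector in $SS(\widetilde\P_{w,\L})$ lies in $X$. The estimate for the proper map $G\times\B\to G$ gives $SS(A)\subseteq SS(K_{w,\L})\subseteq G\times X$.\hfill$\Box$

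\begin{theorem}\label{fixed}For every $g\in G^F$ and every irreducible character $\chi$ of $G^F$ we have $|\chi(g)|\leq C\chi(1)^{\beta(g)}$.
\end{theorem}
\pf Let $A$ and $X$ be as in Proposition~\ref{cone}. Since $A$ is equivariant for conjugation, a covector in $SS(A)\cap T^*_gG$ annihilates $({\rm Ad}(g^{-1})-1)\g$. In other words, it is fixed by $g$. By Lemma~\ref{stalk} over $k$,
$$t_g(A)\leq\dim X^g\leq2\beta(g)D(A).$$
Lemma~\ref{transfer} concludes the proof.\hfill$\Box$

\begin{remark}\label{levi}{\rm Suppose that the connected centralizer of the semisimple part of $g$ lies in a Levi subgroup $L$, of type $J\subseteq\Delta$. Then $X^g\subseteq X\cap{\rm Lie}(L)^*$. If $p$ is very good, nilpotent coadjoint orbits behave as in characteristic zero, so $\beta(g)\leq\alpha_J$. Theorem~\ref{fixed} then gives the exponent $\alpha_J$ of \cite{blst,tt}, with no condition on the splitting of $L$ or on the centre. For classes meeting the open cell, we have not determined the best exponent. It is at most $\min(\frac12,\beta(g))$.}
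\end{remark}

\end{document}
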